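\documentclass[10pt]{amsart}
\usepackage[marginratio=1:1,height=600pt,width=400pt]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\co}[1]{^{\circ {#1}}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}
\numberwithin{equation}{section}

\begin{document}

\title[Unique ergodicity of hedgehogs]{A geometric model for hedgehog dynamics, and unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F50 (Primary), 37A25, 37E10 (Secondary)}

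\begin{abstract}
We prove that a holomorphic map with an irrationally indifferent fixed point is uniquely ergodic on the
boundary of each of its Siegel compacta. This confirms a conjecture of P\'erez-Marco on hedgehogs, for all
maps and all rotation numbers. The proof compares the map with a non-conformal model which preserves
vertical lines, and yields a square-root bound on Birkhoff sums. We also identify the closure of every
orbit in a hedgehog.
\end{abstract}

\maketitle

\renewcommand{\thethm}{\Alph{thm}}
\section{Introduction}

Throughout, $U\subseteq\C$ is an open set containing $0$, and $f:U\to\C$ is an injective holomorphic map
with an \textbf{irrationally indifferent fixed point},
\[f(z)=e^{2\pi i\alpha}z+O(z^2),\qquad \alpha\in\R\setminus\mathbb{Q}.\]
A \textbf{Siegel compactum} of $f$ is a compact connected set $K\subset U$ such that $0\in K$,
$K\neq\{0\}$, $\C\setminus K$ is connected, and $f(K)=K$. P\'erez-Marco \cite{PM97} showed that these sets
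always exist, whether or not $f$ is linearisable at $0$. Those which are not contained in the closure of a
domain of linearisation are called \textbf{hedgehogs}. Siegel compacta come in many shapes. They may contain
combs \cite{Bis05}, have positive area \cite{Bis16}, or be bounded by a pseudo-circle \cite{Chr11}.

P\'erez-Marco conjectured that the dynamics of a hedgehog is nevertheless uniquely ergodic; see \cite{AC18}.
When $K$ has interior, it is filled there by invariant curves, so the question concerns $\partial K$.
Avila and Cheraghi \cite{AC18} confirmed the conjecture for the quadratic polynomials
$e^{2\pi i\alpha}z+z^2$ with $\alpha$ of high type, by means of the Inou--Shishikura renormalisation.
For polynomials, renormalisation theory has since been extended to all rotation numbers
\cite{DL22,DLL26,DLZ26}. Those works rest on critical points and global covering properties, which a general
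germ does not have. In this paper we prove the conjecture with no condition on $f$ or on $\alpha$.

\begin{thm}[Unique ergodicity]\label{T:A}
For every Siegel compactum $K$, the map $f:\partial K\to\partial K$ has exactly one invariant Borel
probability measure $\mu_K$. More precisely, one of the following holds:
\begin{itemize}
\item[(i)] $f$ is not linearisable at $0$, $K=\partial K$, and $\mu_K$ is the Dirac mass at $0$;
\item[(ii)] $f$ is linearisable at $0$, $\inte K$ is a simply connected domain containing $0$, and $\mu_K$
is the harmonic measure of $\inte K$ seen from $0$.
\end{itemize}
\end{thm}

In case (i), therefore, every orbit in the hedgehog spends almost all of its time near the fixed point.
The theorem of \cite{AC18} also covers the post-critical set of the polynomial. That set is outside the
scope of Theorem~\ref{T:A}, since we assume that $f$ is injective near $K$.

Theorem~\ref{T:A} is derived from a quantitative statement. Let $q_n$ denote the denominators of the
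continued fraction convergents of $\alpha$.

\begin{thm}[Birkhoff sums]\label{T:B}
Let $K$ be a Siegel compactum, and let $\varphi$ be holomorphic on a neighbourhood of $K$. Then, as
$n\to\infty$,
\[\sup_{z\in K}\Big|\sum_{j=0}^{q_n-1}\varphi(f\co{j}(z))-q_n\varphi(0)\Big|=o\big(\sqrt{q_n}\big).\]
\end{thm}

This plays the role of the Denjoy--Koksma inequality, on sets which need not be locally connected.
For instance, the choice $\varphi=\log(f'/f'(0))$ gives $\log|(f\co{q_n})'|=o(\sqrt{q_n})$ uniformly on $K$.

Unique ergodicity leads to a description of all the closed invariant sets. We write $\omega(z)$ for the set
of accumulation points of the forward orbit of $z$.

\begin{thm}[Topological dynamics]\label{T:C}
Let $K$ be a Siegel compactum, and let $K_0=\ol{\inte K}\cup\{0\}$.
\begin{itemize}
\item[(i)] $\partial K_0$ is the only minimal set of $f:\partial K\to\partial K$.
\end{itemize}
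If $K\neq K_0$, there are Siegel compacta $K_t$, for $0<t\leq1$, with $K_1=K$, such that $t\mapsto K_t$ is
strictly increasing and continuous in the Hausdorff metric on $[0,1]$, and the following hold.
\begin{itemize}
\item[(ii)] For every $z\in\partial K$ we have $\omega(z)=\partial K_t$, where $t$ is the smallest parameter
with $z\in K_t$.
\item[(iii)] The non-empty closed forward invariant subsets of $\partial K$ are exactly the sets
$\partial K_t$, for $0\leq t\leq1$. Each of them contains a dense orbit.
\end{itemize}
\end{thm}

That hedgehogs form a nested one-parameter family, and that the orbit of almost every point of a
non-linearisable hedgehog for the harmonic measure is dense, go back to P\'erez-Marco \cite{PM94}; see also
\cite{Bis21}. The point of Theorem~\ref{T:C} is that it accounts for every orbit. Classifications of this
kind were obtained by Cheraghi for a topological model \cite{Che21}, and for the attractors of the
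Inou--Shishikura maps of high type \cite{Che25}.

\begin{cor}\label{C:D}
\begin{itemize}
\item[(i)] If $f$ is not linearisable at $0$, any two distinct points $z,z'$ of a Siegel compactum satisfy
\[0=\liminf_{j\to\infty}|f\co{j}(z)-f\co{j}(z')|<\limsup_{j\to\infty}|f\co{j}(z)-f\co{j}(z')|.\]
\item[(ii)] Assume that $U$ is simply connected. If $\Delta$ is a domain with $0\in\Delta$ and
$f(\Delta)=\Delta$ which is compactly contained in $U$, then $f:\partial\Delta\to\partial\Delta$ is minimal
and uniquely ergodic.
\end{itemize}
\end{cor}

Part (i) says that every non-linearisable hedgehog is completely scrambled, in the sense of Huang and Ye
\cite{HY01}. Part (ii) applies to relatively compact Siegel disks, such as those of \cite{Chr11}.

Our construction resembles Cheraghi's model for the renormalisation of irrationally indifferent fixed points
\cite{Che21}. In that work the changes of coordinates are written down first, and the dynamics is derived
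from them. They preserve vertical lines instead of angles, which leaves room for exact functional relations.
A holomorphic map is then studied by showing that it stays within a bounded distance of the model, at every
level of the continued fraction \cite{Che25}. The formula in \cite{Che21} is universal and produces
star-like sets, so it cannot describe every Siegel compactum. Our change of coordinates also preserves vertical lines, but its formula depends
on $K$.

Our model lives on the complement of $K$, and is exactly conjugate to a translation. At level $n$ it provides
a Jordan curve around $K$, with $q_n$ marked points on it. Every orbit of $f$ of length $q_n$ which starts on
this curve passes once near each marked point. We have no useful bound on the individual errors. However,
they are comparable to the sizes of disjoint regions in a thin collar around $K$, so the sum of their squares
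is small. Hence a Birkhoff sum of length $q_n$ is constant along the curve, up to $o(\sqrt{q_n})$. The maximum
principle carries this estimate to the inside of the curve, and the fixed point identifies the constant.

Several ingredients are due to others. The comparison in Lemma~\ref{L:compare} is a form of the complex
Denjoy lemma of Yoccoz \cite{Yoc02}, and our curves are a version of the quasi-invariant curves of
P\'erez-Marco \cite{PM95,PM18}. Proposition~\ref{P:rigid}, the description of $\inte K$, the crossing
argument of Lemma~\ref{L:cross} and the nesting in Lemma~\ref{L:nested} are also essentially his
\cite{PM94,PM95,PM18}. We include their proofs, which are short in this setting. The study of invariant
measures through orbits of length $q_n$ is close in spirit to \cite{AC18}. The new step is the passage from
the area estimate of Lemma~\ref{L:area} to Theorem~\ref{T:B}.

\setcounter{tocdepth}{1}
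\tableofcontents

\renewcommand{\thethm}{\thesection.\arabic{thm}}

\section{The change of coordinates for the model}\label{S:model}

In this section we attach to a Siegel compactum a homeomorphism $Y$ of the upper half-plane $\HH$, and a
model map $T$. Then we record the geometry of the model at each level of the continued fraction.

\subsection{The external map}

We use the following two facts.

\begin{thm}[P\'erez-Marco {\cite[Theorems 1 and 2]{PM97}}]\label{T:PM}
\begin{itemize}
\item[(i)] Let $V$ be a Jordan domain with $0\in V$ and $\ol V\subset U\cap f(U)$. There is a Siegel compactum
which is contained in $\ol V$ and meets $\partial V$.
\item[(ii)] Let $K$ be a Siegel compactum, and let $\psi:\{|\zeta|>1\}\to\C\setminus K$ be a conformal
isomorphism which tends to $\infty$ at $\infty$. Then $\psi^{-1}\circ f\circ\psi$ extends holomorphically
across the unit circle, and induces on it an analytic diffeomorphism with rotation number $\alpha$.
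\end{itemize}
\end{thm}

Fix $K$ and $\psi$ as in part (ii), and let $\Psi(w)=\psi(e^{-2\pi i w})$. This map induces a conformal
isomorphism from $\HH/\Z$ onto $\C\setminus K$. For $t>0$, let
\[N_t=K\cup\Psi(\{w\mid 0<\Im w<t\}).\]
These are Jordan domains, and their closures decrease to $K$ as $t\to0$. By Theorem~\ref{T:PM}, there are
$\sigma>0$ with $N_\sigma\subset U$, and a holomorphic map $g$ on the strip $|\Im w|<\sigma$, such that
\begin{itemize}
\item $g(w+1)=g(w)+1$, and $g$ restricts to an increasing diffeomorphism of $\R$ with translation number
$\theta\in-\alpha+\Z$;
\item $g'$ does not vanish, and $\tau=\sup|g''/g'|$ is finite;
\item if $0<\Im w<\sigma$, then $g(w)\in\HH$ and $f(\Psi(w))=\Psi(g(w))$.
\end{itemize}
The variation of $\log g'$ over a real period is at most $\tau$. By Denjoy's theorem and Denjoy's inequality
\cite[Chapter VI]{Her79}, there is an increasing homeomorphism $H$ of $\R$ such that
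\[H(x+1)=H(x)+1,\qquad g(H(x))=H(x+\theta),\]
and for all $n\geq1$ we have
\begin{equation}\label{E:denjoy}
e^{-\tau}\leq(g\co{q_n})'\leq e^{\tau}\quad\text{on }\R.
\end{equation}

\subsection{Explicit formula, and functional relations}

Let $\kappa=e^{-2\tau}/8$. For $x\in\R$ and $y\geq0$, define
\[Y(x+iy)=H(x)+i\kappa\big(H(x+y)-H(x)\big).\]
This is a homeomorphism of $\ol\HH$ which sends vertical lines to vertical lines. The \textbf{model map} is
\[T(u+iv)=g(u)+i\kappa\big(g(u+v/\kappa)-g(u)\big),\qquad u\in\R,\ v\geq0.\]
It agrees with $g$ on $\R$. Directly from the definitions,
\begin{equation}\label{E:relations}
Y(w+1)=Y(w)+1,\qquad Y(w+\theta)=T(Y(w)).
\end{equation}
Thus $T$ preserves the image under $Y$ of each horizontal line, even when $g$ has no invariant curve near
$\R$ other than $\R$ itself.

\subsection{The levels of the model}

Fix $n\geq2$. To lighten the notation we write
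\[q=q_n,\qquad\beta=\dist(q_{n-1}\alpha,\Z).\]
By the basic properties of continued fractions \cite{Khi64},
\begin{equation}\label{E:cf}
\frac1{2q}<\beta<\frac1q,\qquad\dist(j\theta,\Z)\geq\beta\quad\text{for }0<j<q,
\end{equation}
and there is an integer $p$, coprime to $q$, with $|\theta-p/q|<1/q^2$.

The \textbf{height function} and the curve of level $n$ are
\[\ell(x)=H(x+\beta)-H(x),\qquad\Gamma(x)=Y(x+i\beta)=H(x)+i\kappa\ell(x).\]
By \eqref{E:relations}, $T(\Gamma(x))=\Gamma(x+\theta)$. Let $t_n=\max\ell$. Since $H$ is uniformly
continuous, $t_n\to0$ as $n\to\infty$.

\begin{lem}\label{L:height}
For every $x\in\R$ the following hold:
\begin{itemize}
\item[(i)] $\sum_{j=0}^{q-1}\ell(x+j\theta)\leq1$;
\item[(ii)] $e^{-\tau}\ell(x)\leq\ell(x\pm\beta)\leq e^{\tau}\ell(x)$;
\item[(iii)] if $|x'-x|\leq\beta$, then $\ell(x')\leq2e^\tau\ell(x)$;
\item[(iv)] for $0\leq j\leq q$,
\[e^{-\tau}\,\frac{\ell(x+j\theta)}{\ell(x)}\leq(g\co{j})'(H(x))\leq e^{\tau}\,\frac{\ell(x+j\theta)}{\ell(x)}.\]
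\end{itemize}
\end{lem}

\begin{proof}
Let $J=H([x,x+\beta])$. The interval $g\co{j}(J)$ has length $\ell(x+j\theta)$. By \eqref{E:cf}, for
$0\leq j<q$ these intervals have disjoint interiors modulo $\Z$. This gives (i).

Modulo $\Z$, $q_{n-1}\theta$ is equal to $\beta$ or to $-\beta$. So \eqref{E:denjoy} gives (ii) for one of
the two signs and all $x$. The other sign follows by replacing $x$ with $x\mp\beta$.

In (iii), the interval $[x',x'+\beta]$ lies in $[x-\beta,x+\beta]$ or in $[x,x+2\beta]$. Hence
$\ell(x')\leq(1+e^\tau)\ell(x)$, by (ii).

By the chain rule and (i), for $j\leq q$ the oscillation of $\log(g\co{j})'$ on $J$ is at most $\tau$.
The mean value of $(g\co{j})'$ on $J$ is $\ell(x+j\theta)/\ell(x)$. This gives (iv).
\end{proof}

Replacing $\theta$ by $p/q$ in \eqref{E:relations} closes up the model orbits. Accordingly, we mark the points
\[w_k=\Gamma(k/q),\qquad k\in\Z.\]
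They satisfy $w_{k+q}=w_k+1$.

\section{The map \texorpdfstring{$f$}{f} versus the model}\label{S:compare}

In this section we show that orbits of length $q_n$ follow the model, and we estimate the errors in the
dynamical plane of $f$. From now on, $n$ is large enough that $t_n<\sigma$. We write $d_\HH$ for the distance
in the hyperbolic metric $|dw|/\Im w$.

\subsection{Comparison in the half-plane}

\begin{lem}\label{L:compare}
Let $w=H(x)+iv$ with $0<v\leq\kappa\ell(x)$, and let $\lambda_j=(g\co{j})'(H(x))$. For $0\leq j\leq q$, the
point $g\co{j}(w)$ is defined, and
\[g\co{j}(w)=H(x+j\theta)+iv\lambda_j(1+\xi_j),\qquad|\xi_j|\leq1/2.\]
In particular, $0<\Im g\co{j}(w)<t_n$.
\end{lem}

\begin{proof}
Let $u=H(x)$. By Lemma~\ref{L:height}-(iv), for $0\leq k\leq q$ we have
\begin{equation}\label{E:size}
v\lambda_k\leq\kappa e^\tau\ell(x+k\theta)=\tfrac18e^{-\tau}\ell(x+k\theta).
\end{equation}
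We show by induction on $j$ that $g\co{j}$ is defined near the segment $[u,w]$, and that
$|(g\co{j})'/\lambda_j-1|\leq1/2$ on that segment. The lemma then follows by integration and \eqref{E:size}.

The claim is clear for $j=0$. Let $1\leq j\leq q$, and assume it for all $k<j$. For $\zeta\in[u,w]$ and $k<j$,
\[|g\co{k}(\zeta)-g\co{k}(u)|\leq\tfrac32v\lambda_k\leq\tfrac3{16}e^{-\tau}\ell(x+k\theta)<\sigma.\]
So $g\co{k}(\zeta)$ lies in the strip, and $g\co{j}$ is defined near $\zeta$. On the strip, $\log g'$ is
$\tau$-Lipschitz. By the chain rule and Lemma~\ref{L:height}-(i), $(g\co{j})'(\zeta)=\lambda_je^\eta$, where
\[|\eta|\leq\tfrac3{16}\tau e^{-\tau}\sum_{k=0}^{j-1}\ell(x+k\theta)\leq\tfrac3{16}.\]
Since $e^{3/16}-1<1/2$, the induction is complete.
\end{proof}

Let $c=e^{-2\tau}/3$, and consider the following band, whose upper boundary is the curve $\Gamma$:
\[A_n=\{H(x)+iv\mid x\in\R,\ c\kappa\ell(x)\leq v\leq\kappa\ell(x)\}.\]

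\begin{propo}\label{P:shadow}
There is a constant $R$, depending only on $\tau$, with the following property. For every $w\in A_n$ there is
an integer $m$ such that
\[d_\HH\big(g\co{j}(w),w_{m+jp}\big)\leq R\qquad\text{for }0\leq j\leq q.\]
\end{propo}

\begin{proof}
Write $w=H(x)+iv$. By Lemma~\ref{L:height}-(iv), the ratio of $v\lambda_j$ to $\kappa\ell(x+j\theta)$ lies in
$[ce^{-\tau},e^\tau]$. By Lemma~\ref{L:compare}, the distance from $g\co{j}(w)$ to the point
$T\co{j}(\Gamma(x))=\Gamma(x+j\theta)$ is then bounded in terms of $\tau$.

Let $m$ be the integer part of $qx$. For $0\leq j\leq q$,
\[\Big|x+j\theta-\frac{m+jp}{q}\Big|\leq\frac1q+\frac j{q^2}\leq\frac2q<4\beta.\]
It remains to bound $d_\HH(\Gamma(x'),\Gamma(x''))$ when $x'\leq x''\leq x'+4\beta$. By
Lemma~\ref{L:height}-(iii), the ratio of $\ell(x')$ and $\ell(x'')$, in either order, is at most
$(2e^\tau)^4$. By Lemma~\ref{L:height}-(ii),
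\[0\leq H(x'')-H(x')\leq\sum_{k=0}^3\ell(x'+k\beta)\leq4e^{3\tau}\ell(x').\]
These give a bound which depends only on $\tau$.
\end{proof}

\subsection{The area estimate}

Let $r(w)=|\Psi'(w)|\Im w$. This is the norm of the derivative of $\Psi$, from the hyperbolic metric to the
Euclidean metric. Define
\[z_k=\Psi(w_k),\qquad r_k=r(w_k),\qquad\eps_n=\big(\area(N_{t_n}\setminus K)/\pi\big)^{1/2}.\]
Both $z_k$ and $r_k$ depend only on $k$ modulo $q$. The sets $N_t\setminus K$ are bounded and decrease to the
empty set as $t\to0$. Hence $\eps_n\to0$, even if $K$ has positive area.

\begin{lem}\label{L:area}
We have $\sum_{k=0}^{q-1}r_k^2\leq\eps_n^2$. In particular,
\[\max_k r_k\leq\eps_n,\qquad\sum_{k=0}^{q-1}r_k\leq\eps_n\sqrt q.\]
\end{lem}

\begin{proof}
Let $x_k=k/q$, and let $B_k\subset\HH$ be the open Euclidean disk of radius $\Im w_k=\kappa\ell(x_k)$ about
$w_k$. Since $x_{k+1}-x_k>\beta$, Lemma~\ref{L:height}-(ii) gives
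\[H(x_{k+1})-H(x_k)\geq\max\{\ell(x_k),\ell(x_{k+1}-\beta)\}\geq e^{-\tau}\max\{\ell(x_k),\ell(x_{k+1})\}.\]
As $\kappa\leq e^{-\tau}/8$, the projection of $B_k$ to $\R$ lies strictly to the left of the projection of
$B_{k+1}$. So the disks $B_k$, for $k\in\Z$, are pairwise disjoint. Since $B_{k+q}=B_k+1$, the map $\Psi$ is
injective on $B_0\cup\dots\cup B_{q-1}$, and it sends this set into $N_{t_n}\setminus K$. As $|\Psi'|^2$ is
subharmonic, its integral over $B_k$ is at least $\pi r_k^2$. Therefore
\[\pi\sum_{k=0}^{q-1}r_k^2\leq\sum_{k=0}^{q-1}\area\Psi(B_k)\leq\area(N_{t_n}\setminus K).\]
The last inequality of the lemma is the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Comparison in the dynamical plane}

Let $\gamma_n=\Psi(\Gamma(\R))$, and
\[D_n=K\cup\Psi\big(\{H(x)+iv\mid x\in\R,\ 0<v\leq\kappa\ell(x)\}\big).\]
The set $D_n$ is compact, its boundary is the Jordan curve $\gamma_n$, and
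\[K\subset\inte D_n\subset D_n\subset N_{t_n},\qquad\gamma_n\subset\Psi(A_n).\]

\begin{propo}\label{P:cycle}
There is a constant $C$, depending only on $\tau$, such that for all large $n$ the following hold:
\begin{itemize}
\item[(i)] for $0\leq j\leq q$, $f\co{j}$ is holomorphic near $D_n$, and $f\co{j}(D_n)\subset N_{t_n}$;
\item[(ii)] for every $z\in\Psi(A_n)$ there is an integer $m$ such that
\[|f\co{j}(z)-z_{m+jp}|\leq Cr_{m+jp}\qquad\text{for }0\leq j\leq q.\]
\end{itemize}
\end{propo}

\begin{proof}
Part (i) follows from Lemma~\ref{L:compare}, the relation $f\circ\Psi=\Psi\circ g$, and $f(K)=K$.

If $0<\Im\zeta\leq1/2$, then $\Psi$ is injective on the open disk of radius $\Im\zeta$ about $\zeta$.
Bieberbach's inequality gives $|\Psi''(\zeta)/\Psi'(\zeta)|\leq4/\Im\zeta$, and hence
$|\nabla\log r(\zeta)|\leq5/\Im\zeta$. Let $n$ be so large that $e^Rt_n\leq1/2$. The closed hyperbolic disk
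of radius $R$ about $w_k$ then lies in $\{\Im\zeta\leq1/2\}$, so $r\leq e^{5R}r_k$ on that disk. Integrating
along a geodesic, we obtain
\[|\Psi(\zeta)-z_k|\leq Re^{5R}r_k\qquad\text{whenever }d_\HH(\zeta,w_k)\leq R.\]
Now (ii) follows from Proposition~\ref{P:shadow}, with $C=Re^{5R}$.
\end{proof}

The next lemma says that an orbit can leave $D_n$ only through the band. It is needed only in
Section~\ref{S:topology}.

\begin{lem}\label{L:exit}
If $z\in D_n$ and $f(z)\notin D_n$, then $z\in\Psi(A_n)$.
\end{lem}

\begin{proof}
As $z\notin K$, we may write $z=\Psi(w)$ with $w=H(x)+iv$ and $0<v\leq\kappa\ell(x)$. Write
$g(w)=H(x')+iv'$. The hypothesis says that $v'>\kappa\ell(x')$. By Lemma~\ref{L:compare} and \eqref{E:size},
\[|H(x')-H(x+\theta)|\leq\tfrac12v\lambda_1\leq\tfrac1{16}e^{-\tau}\ell(x+\theta).\]
By Lemma~\ref{L:height}-(ii), this is less than both $\ell(x+\theta)$ and $\ell(x+\theta-\beta)$. Hence
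$|x'-(x+\theta)|\leq\beta$. Parts (iii) and (iv) of that lemma now give
\[\frac{\kappa\ell(x+\theta)}{2e^\tau}\leq\kappa\ell(x')<v'\leq\frac32v\lambda_1
\leq\frac32e^\tau v\,\frac{\ell(x+\theta)}{\ell(x)}.\]
Therefore $v>c\kappa\ell(x)$.
\end{proof}

\section{Invariant measures on \texorpdfstring{$K$}{K}}\label{S:measures}

In this section we prove Theorems~\ref{T:B} and \ref{T:A}.

\subsection{Birkhoff sums}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Choose $s>0$ such that $\varphi$ is holomorphic on $N_s$ and $M=\sup_{N_s}|\varphi'|$ is finite. For large
$n$, the closed $C\eps_n$-neighbourhood of $N_{t_n}$ is contained in $N_s$. By
Proposition~\ref{P:cycle}-(i), the function
\[S_n=\sum_{j=0}^{q-1}\varphi\circ f\co{j}\]
is holomorphic near $D_n$. Consider the constant $b_n=\sum_{k=0}^{q-1}\varphi(z_k)$.

Let $z\in\gamma_n$, and let $m$ be as in Proposition~\ref{P:cycle}-(ii). The segment from $f\co{j}(z)$ to
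$z_{m+jp}$ has length at most $C\eps_n$, so it lies in $N_s$. As $p$ and $q$ are coprime, the integers
$m+jp$, for $0\leq j<q$, represent each class modulo $q$ exactly once. By Lemma~\ref{L:area},
\[|S_n(z)-b_n|\leq\sum_{j=0}^{q-1}\big|\varphi(f\co{j}(z))-\varphi(z_{m+jp})\big|
\leq CM\sum_{k=0}^{q-1}r_k\leq CM\eps_n\sqrt q.\]
The constant $b_n$ does not depend on $z$. By the maximum principle, the inequality
$|S_n-b_n|\leq CM\eps_n\sqrt q$ holds on all of $D_n$. In particular it holds at $0$, where
$S_n(0)=q\varphi(0)$. We conclude that
\[\sup_{z\in K}|S_n(z)-q_n\varphi(0)|\leq2CM\eps_n\sqrt{q_n}.\]
Since $\eps_n\to0$, this proves the theorem.
\end{proof}

\begin{cor}\label{C:represent}
If $\mu$ is an $f$-invariant Borel probability measure on $K$, then $\int P\,d\mu=P(0)$ for every polynomial
$P$.
\end{cor}

\begin{proof}
By invariance, $\int P\,d\mu$ is the integral of $q_n^{-1}\sum_{j<q_n}P\circ f\co{j}$. By Theorem~\ref{T:B},
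these functions tend to $P(0)$ uniformly on $K$.
\end{proof}

\subsection{The interior of \texorpdfstring{$K$}{K}}

\begin{propo}[P\'erez-Marco]\label{P:rigid}
The iterates $f\co{q_n}$ converge to the identity uniformly on $K$.
\end{propo}

\begin{proof}
Use Proposition~\ref{P:cycle}-(ii) with $j=0$ and $j=q$. As $z_{m+qp}=z_m$, we get
$|f\co{q}(z)-z|\leq2C\eps_n$ on $\gamma_n$. By the maximum principle, this also holds on $K$.
\end{proof}

\begin{lem}\label{L:disk}
Let $\Omega\subset U$ be a bounded simply connected domain with $0\in\Omega$ and $f(\Omega)=\Omega$. Then $f$
is conformally conjugate on $\Omega$ to the rotation by $2\pi\alpha$ of the unit disk. Moreover, any Siegel
compactum which is not contained in $\Omega$ contains $\Omega$.
\end{lem}

\begin{proof}
The first part follows from the Riemann mapping theorem and the Schwarz lemma. Thus $\Omega\setminus\{0\}$ is
a union of invariant Jordan curves around $0$, and every orbit on such a curve is dense in it. A connected set
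which contains $0$ and a point outside $\Omega$ meets each of these curves. If it is also closed and
invariant, it contains all of them.
\end{proof}

\begin{lem}\label{L:interior}
If $f$ is not linearisable at $0$, then $\inte K$ is empty. If $f$ is linearisable at $0$, then $\inte K$ is
an invariant simply connected domain which contains $0$.
\end{lem}

\begin{proof}
Let $W$ be a component of $\inte K$. It is simply connected, because $\C\setminus K$ is connected. The map
$f$ permutes the components of $\inte K$. By Proposition~\ref{P:rigid}, $f\co{q_n}(W)=W$ for all large $n$.
As $q_n$ and $q_{n+1}$ are coprime, $f(W)=W$.

Under an automorphism of the disk with no fixed point, every orbit eventually leaves every compact set. This
is excluded by Proposition~\ref{P:rigid}, so $f$ has a fixed point $a\in W$. Applying
Corollary~\ref{C:represent} to the Dirac mass at $a$ and $P(z)=z$, we get $a=0$.

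So $\inte K$ has at most one component, and that component contains $0$. If it exists, $f$ is linearisable by
Lemma~\ref{L:disk}. Conversely, if $f$ is linearisable, we apply Lemma~\ref{L:disk} to a small invariant disk
about $0$, and obtain $0\in\inte K$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:A}}

We use the Walsh--Lebesgue theorem \cite[Theorem II.3.3]{Gam69}: if $K\subset\C$ is compact and
$\C\setminus K$ is connected, then every continuous real function on $\partial K$ is a uniform limit of real
parts of polynomials.

\begin{proof}[Proof of Theorem~\ref{T:A}]
The compact set $\partial K$ is invariant, so it carries an invariant probability measure. By
Corollary~\ref{C:represent}, every such measure $\mu$ satisfies
\begin{equation}\label{E:represent}
\int P\,d\mu=P(0)\qquad\text{for all polynomials }P.
\end{equation}
By the Walsh--Lebesgue theorem, at most one probability measure on $\partial K$ satisfies
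\eqref{E:represent}. This proves unique ergodicity.

It remains to identify the measure, using Lemma~\ref{L:interior}. If $f$ is not linearisable, then
$K=\partial K$, and the Dirac mass at $0$ satisfies \eqref{E:represent}. Otherwise, the harmonic measure of
$\inte K$ seen from $0$ is carried by $\partial(\inte K)\subseteq\partial K$, and satisfies
\eqref{E:represent}.
\end{proof}

\section{Topological dynamics on \texorpdfstring{$\partial K$}{the boundary of K}}\label{S:topology}

In this section we prove Theorem~\ref{T:C} and Corollary~\ref{C:D}. Recall that
$K_0=\ol{\inte K}\cup\{0\}$. By Proposition~\ref{P:rigid}, every point of a Siegel compactum is recurrent. So
$\omega(z)$ contains $z$, and is the closure of the forward orbit of $z$.

\subsection{The minimal set}

\begin{propo}\label{P:minimal}
The set $\partial K_0$ is an invariant subset of $\partial K$, and $\partial K_0\subseteq\omega(z)$ for every
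$z\in\partial K$.
\end{propo}

\begin{proof}
We claim that $\partial K_0$ is the support of $\mu_K$. This is clear if $\inte K$ is empty. Otherwise
$\inte K_0=\inte K$, so $\partial K_0=\partial(\inte K)$. The harmonic measure of a bounded simply connected
domain has full support in the boundary, since such a domain is regular for the Dirichlet problem. This proves
the claim, and hence the first statement.

For $z\in\partial K$, the set $\omega(z)\subseteq\partial K$ carries an invariant probability measure. By
Theorem~\ref{T:A}, that measure is $\mu_K$.
\end{proof}

\subsection{Orbits which approach a Siegel compactum}

\begin{lem}\label{L:cross}
Let $K$ and $L$ be Siegel compacta, and let $z\in K\setminus L$. If $\omega(z)$ meets $L$, then
$\partial L\subseteq\omega(z)$.
\end{lem}

\begin{proof}
We apply Section~\ref{S:compare} to $L$. For large $n$, the compact set $D_n$ is a neighbourhood of $L$ which
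does not contain $z$. The orbit of $z$ enters $D_n$ by hypothesis, and later leaves it since $z$ is recurrent.
By Lemma~\ref{L:exit}, the orbit meets $\Psi(A_n)$. By Proposition~\ref{P:cycle}-(ii) and Lemma~\ref{L:area},
it passes within $C\eps_n$ of every $z_k$. By the same proposition with $j=0$, every point of $\gamma_n$ is
within $C\eps_n$ of some $z_k$. So the orbit passes within $2C\eps_n$ of every point of $\gamma_n$.

Let $B$ be an open disk centred at a point of $\partial L$. It contains a point outside $L$, which is outside
$D_n$ for large $n$. It also contains a point of $D_n$. Hence $B$ meets $\gamma_n$ for all large $n$. As
$\eps_n\to0$, the orbit of $z$ meets $\ol B$ or comes arbitrarily close to it. Since $B$ is arbitrary,
$\partial L\subseteq\omega(z)$.
\end{proof}

\begin{lem}\label{L:nested}
If $K$ and $L$ are Siegel compacta, then $K\subseteq L$ or $L\subseteq K$.
\end{lem}

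\begin{proof}
Assume that neither inclusion holds. By Lemmas~\ref{L:disk} and \ref{L:interior}, $\inte L\subseteq K$ and
$\inte K\subseteq L$. So $\inte K=\inte L$, and $K_0\subseteq L$. Choose $z\in K\setminus L$. Then
$z\in\partial K$, and $\omega(z)$ meets $L$ by Proposition~\ref{P:minimal}. By Lemma~\ref{L:cross},
$\partial L\subseteq\omega(z)\subseteq K$. Therefore $L\subseteq K$, which is a contradiction.
\end{proof}

\subsection{The one-parameter family}

Fix a Siegel compactum $K\neq K_0$. Let $\mathcal K$ be the collection of all compact connected sets $L$ with
$K_0\subseteq L\subseteq K$ and $f(L)=L$. It contains $K_0$ and $K$.

Let $L\in\mathcal K$. A bounded component of $\C\setminus L$ would be an open subset of $K$, and so would lie
in $\inte K\subseteq L$. Hence $\C\setminus L$ is connected. Thus $L$ is either $\{0\}$ or a Siegel
compactum, and
\begin{equation}\label{E:boundary}
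\partial L=L\setminus\inte K.
\end{equation}
By Lemma~\ref{L:nested}, $\mathcal K$ is totally ordered by inclusion.

\begin{propo}\label{P:arc}
There is a strictly increasing bijection $t\mapsto K_t$ from $[0,1]$ onto $\mathcal K$, such that $K_t$ and
$\partial K_t$ depend continuously on $t$ in the Hausdorff metric.
\end{propo}

\begin{proof}
First we show that between any two elements $L\subsetneq L'$ of $\mathcal K$ there is a third one. Choose
$a\in L'\setminus L$. There is a Jordan domain $V\supset L$ with $\ol V\subset U\cap f(U)$ and
$a\notin\ol V$. Indeed, we may take one of the domains $N_t$ associated to $L$, or a small disk if $L=\{0\}$.
By Theorem~\ref{T:PM}-(i), there is a Siegel compactum $L''\subseteq\ol V$ which meets $\partial V$. It is
not contained in $L$, and does not contain $L'$. By Lemma~\ref{L:nested},
$L\subsetneq L''\subsetneq L'$. In particular, $L''\in\mathcal K$.

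The conditions which define $\mathcal K$ pass to Hausdorff limits, so $\mathcal K$ is compact. Let
$(a_k)_{k\geq1}$ be a dense sequence in $K$. The function
\[L\mapsto-\sum_{k\geq1}2^{-k}\dist(a_k,L)\]
is continuous and strictly increasing on $\mathcal K$. So it is a homeomorphism onto a compact subset of $\R$.
By the first paragraph, this subset is an interval, which we rescale to $[0,1]$.

Finally, let $s<t$. By \eqref{E:boundary}, $\partial K_s\subseteq\partial K_t$. Any point of $\partial K_t$
lies outside $\inte K_s$, so its distances to $K_s$ and to $\partial K_s$ are equal. Hence the Hausdorff
distance between $\partial K_s$ and $\partial K_t$ is at most the one between $K_s$ and $K_t$.
\end{proof}

\subsection{Proofs of Theorem~\ref{T:C} and Corollary~\ref{C:D}}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Part (i) follows from Proposition~\ref{P:minimal}. Assume that $K\neq K_0$, and take the family $K_t$ from
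Proposition~\ref{P:arc}.

{\em Part (ii).} Let $z\in\partial K$. By continuity, there is a smallest $t=t(z)$ with $z\in K_t$. By
\eqref{E:boundary}, $z\in\partial K_t$, so $\omega(z)\subseteq\partial K_t$. By Proposition~\ref{P:minimal},
$\partial K_0\subseteq\omega(z)$. This settles the case $t=0$. If $t>0$ and $0<s<t$, then $z\notin K_s$ and
$\omega(z)$ meets $K_s$. By Lemma~\ref{L:cross}, $\partial K_s\subseteq\omega(z)$. Letting $s\to t$, we obtain
$\partial K_t\subseteq\omega(z)$.

{\em Part (iii).} Each $\partial K_t$ is a closed invariant subset of $\partial K$. Conversely, let
$X\subseteq\partial K$ be non-empty, closed and forward invariant. By recurrence and part (ii),
\[X=\bigcup_{z\in X}\omega(z)=\bigcup_{z\in X}\partial K_{t(z)}.\]
Since $X$ is closed, $X=\partial K_t$ for $t=\sup_{z\in X}t(z)$.

Every orbit in $\partial K_0$ is dense in it. Let $0\leq s<t$, and choose $z\in K_t\setminus K_s$. The orbit
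of $z$ lies in $\partial K_t\setminus K_s$, because $f$ is injective and $f(K_s)=K_s$. By part (ii), it
accumulates at every point of $\partial K_s$. So $\partial K_s$ is nowhere dense in $\partial K_t$. By the
Baire category theorem, applied to a sequence of parameters increasing to $t$, some point of $\partial K_t$
lies in no $K_s$ with $s<t$. By part (ii), its orbit is dense in $\partial K_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:D}]
(i) By Theorem~\ref{T:A}, the Birkhoff averages of the function $\zeta\mapsto|\zeta|$ tend to $0$ along every
orbit in the Siegel compactum. So the averages of $|f\co{j}(z)|+|f\co{j}(z')|$ tend to $0$, and the lower
limit vanishes. By Proposition~\ref{P:rigid}, the upper limit is at least $|z-z'|$.

(ii) Let $K$ be the union of $\ol\Delta$ and the bounded components of its complement. Since $U$ is simply
connected, $K\subset U$, and those components are the components of $U\setminus\ol\Delta$ which are
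relatively compact in $U$. The same description holds in $f(U)$. As $f:U\to f(U)$ is a homeomorphism which
preserves $\ol\Delta$, we have $f(K)=K$. Thus $K$ is a Siegel compactum, with
$\partial K\subseteq\partial\Delta$.

By Lemmas~\ref{L:disk} and \ref{L:interior}, $f$ is conjugate to an irrational rotation on
$\inte K\supseteq\Delta$. In the linearising coordinate, the invariant domain $\Delta$ is a round disk about
$0$. Indeed, it contains $0$, and it contains every centred circle which it meets, because its complement is
closed and invariant. Since $\ol\Delta$ meets $\partial K$, we must have $\Delta=\inte K$. Hence
$K_0=\ol\Delta$ and $\partial K_0=\partial\Delta$. The result follows from Theorems~\ref{T:A} and \ref{T:C}.
\end{proof}

\end{document}
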